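\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\setlist[enumerate]{nolistsep,label=\rm(\roman*)}

\title{Cycle factors in expander graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the eigenvalue condition that forces a factor of odd cycles of any given length. We prove that for every $\ell\ge3$ there is $\eps>0$ such that every $(n,d,\lambda)$-graph with $\lambda^{\ell-2}\le\eps d^{\ell-1}/n$ contains a $C_\ell$-factor when $\ell\mid n$. In fact, it contains every $n$-vertex graph of maximum degree two and girth at least $\ell$.

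For odd $\ell$ the condition is optimal by a construction of Alon and Kahale. The case $\ell=3$ is the Krivelevich--Sudakov--Szab\'o conjecture, proved by Morris. For longer cycles of fixed length, the best previous condition was the one for triangles.

The proof uses iterative absorption along a vortex of random sets. We control these sets with hypergraph containers, and we finish with an absorber built from random walks on an auxiliary expander of paths.
\end{abstract}

\section{Introduction}
Much of extremal graph theory asks when a graph must contain a prescribed spanning subgraph. In dense graphs the answer is often a minimum degree condition, as in Dirac's theorem~\cite{Dirac}. In random graphs it is a threshold. For example, Johansson, Kahn and Vu~\cite{JKV} found the threshold for a \emph{$C_\ell$-factor}, that is, a family of disjoint $\ell$-cycles covering all vertices.

For sparse deterministic graphs, the standard hypothesis is spectral. We call $G$ an \emph{$(n,d,\lambda)$-graph} if it has $n$ vertices, is regular of degree $d\ge1$, and all its eigenvalues except the largest lie in $[-\lambda,\lambda]$. We refer to the survey~\cite{KS} for background. Optimal conditions on $\lambda$ are known for very few subgraphs. One of them is the Hamilton cycle, for which Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} showed that $\lambda\le\eps d$ suffices. Another is an odd cycle of fixed length.

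\begin{theorem}[\cite{KS,AK}]\label{thm:one}
Let $\ell\ge3$ be odd. Every $(n,d,\lambda)$-graph with $\lambda^{\ell-2}=o(d^{\ell-1}/n)$ contains $C_\ell$. On the other hand, for infinitely many $n$ there is an $(n,d,\lambda)$-graph with $d=\Theta(n^{2/\ell})$ and $\lambda=O(\sqrt d)$ that has no odd cycle of length at most $\ell$.
\end{theorem}

The construction is due to Alon~\cite{Alon} for $\ell=3$ and to Alon and Kahale~\cite{AK} in general. Berger, Lee and Schacht~\cite{BLS} proved a Tur\'an-type theorem for odd cycles under the same condition.

In 2004, Krivelevich, Sudakov and Szab\'o~\cite{KSS} conjectured that the condition for one triangle already forces a triangle factor. After progress in~\cite{ABHKP,Nenadov}, this was confirmed by Morris~\cite{Morris}. Together with work of Han, Kohayakawa, Morris and Person~\cite{HKMP} on longer cycles, his theorem gives the following.

\begin{theorem}[\cite{HKMP,Morris}]\label{thm:morris}
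There is $\eps>0$ such that every $(n,d,\lambda)$-graph with $\lambda\le\eps d^2/n$ contains every graph with at most $n$ vertices and maximum degree at most two.
\end{theorem}

To our knowledge, no weaker condition was known to force a $C_\ell$-factor for any fixed $\ell\ge4$. This leaves a polynomial gap between Theorems~\ref{thm:one} and~\ref{thm:morris}. When $\lambda=O(\sqrt d)$, a single odd cycle $C_\ell$ appears at degree of order $n^{2/\ell}$, while a $C_\ell$-factor was guaranteed only at degree of order $n^{2/3}$. Our first result closes the gap.

\begin{theorem}\label{thm:factor}
For every $\ell\ge3$ there is $\eps>0$ such that the following holds. If $G$ is an $(n,d,\lambda)$-graph with $\ell\mid n$ and
\begin{equation}\label{eq:hyp}
\lambda^{\ell-2}\le\eps\,\frac{d^{\ell-1}}{n},
\end{equation}
then $G$ contains a $C_\ell$-factor.
\end{theorem}

The cycles need not have equal lengths.

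\begin{theorem}\label{thm:univ}
For every $\ell\ge3$ there is $\eps>0$ such that every $(n,d,\lambda)$-graph satisfying~\eqref{eq:hyp} contains every graph with at most $n$ vertices, maximum degree at most two, and no cycle shorter than $\ell$.
\end{theorem}

For odd $\ell$, both results are optimal up to the value of $\eps$. Indeed, the graphs in Theorem~\ref{thm:one} satisfy $\lambda^{\ell-2}=O(d^{\ell-1}/n)$. Replacing each vertex by $k$ twins multiplies $n$, $d$ and $\lambda$ by $k$ and creates no odd cycle of length at most $\ell$. This gives $C_\ell$-free examples with degrees ranging from order $n^{2/\ell}$ to order $n$. For even $\ell$ we improve on Theorem~\ref{thm:morris}, but we do not claim optimality. We use neither of the two earlier theorems in the proofs, so we also obtain a short new proof of Theorem~\ref{thm:morris}.

Our strategy comes from the work of Chen, Chen, Han and Zhao~\cite{CCHZ} on triangle factors in random subgraphs of expanders. They carry out iterative absorption (see also~\cite{KKO,PSSS}) in a sparse host. They take random vertex sets of geometrically decreasing sizes, tile most of each set, and cover the leftover using the next one. A second reservoir serves the few vertices for which this fails.

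Two parts of their argument are unavailable under~\eqref{eq:hyp}. First, they show that the random sets inherit the eigenvalue condition, using~\cite{FHMV}. This is false when~\eqref{eq:hyp} is tight and $\lambda=\Theta(\sqrt d)$. We use containers to pass on only the property needed for covering down. Second, they tile the last set by Morris's theorem. We build an absorber instead. It is made of chains of exchanges, in the spirit of the diamond chains of Krivelevich~\cite{Kriv} and Nenadov~\cite{Nenadov}. Our host may have no $4$-cycles, so we exchange halves of cycles in place of single vertices. The chains have logarithmic length, and the vortex makes the set to be absorbed small enough to pay for this.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:pre} lists notation and tools. In Section~\ref{sec:count} we count cycles and link pairs of vertices. Section~\ref{sec:random} treats random subsets, and Section~\ref{sec:abs} constructs the absorber. We prove Theorem~\ref{thm:factor} in Section~\ref{sec:iter} and Theorem~\ref{thm:univ} in Section~\ref{sec:univ}. Section~\ref{sec:conc} contains open questions.

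\section{Preliminaries}\label{sec:pre}
A \emph{$j$-walk} is a walk with $j$ edges, and a random walk moves to a uniformly random neighbor at each step. A \emph{$q$-random subset} contains each element independently with probability $q$. To choose disjoint $q_i$-random subsets, we put each element independently into the $i$th subset with probability $q_i$. For a matrix $M$ we write $M(v,Z)=\sum_{z\in Z}M(v,z)$. The notation $x\ll y$ means that $x$ is sufficiently small in terms of $y$.

\begin{lemma}[Chernoff's bound, see~\cite{JLR}]\label{lem:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,m]$, or let $X$ be hypergeometric and $m=1$. For $x>0$ and $\mu\ge\EE X$,
\[
\PP[X\ge(1+x)\mu]\le e^{-x^2\mu/((2+x)m)}\quad\text{and}\quad \PP[X\le(1-x)\EE X]\le e^{-x^2\EE X/(2m)}.
\]
\end{lemma}

\begin{lemma}[\cite{McD}, McDiarmid's inequality]\label{lem:mcd}
Let $X$ be a function of independent random variables, and suppose that changing the $i$th variable changes $X$ by at most $c_i$. Then $\PP[X\le\EE X-x]\le\exp(-2x^2/\sum_i c_i^2)$ for $x>0$.
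\end{lemma}

\begin{lemma}[\cite{Haxell}, Haxell's theorem]\label{lem:haxell}
Let $\mathcal H_1,\dots,\mathcal H_m$ be finite families of sets of size at most $s$. Suppose that for every nonempty $J\subseteq[m]$ and every set $Z$ with $|Z|\le2s|J|$, some member of $\bigcup_{i\in J}\mathcal H_i$ avoids $Z$. Then there are pairwise disjoint sets $H_i\in\mathcal H_i$, $i\in[m]$.
\end{lemma}

In an edge-weighted graph, let $\operatorname{vol}(Y)$ be the sum of the weighted degrees in $Y$.

\begin{lemma}[\cite{SJ}, Cheeger's inequality]\label{lem:cheeger}
Suppose that an edge-weighted graph has positive degrees and that every cut $(Y,Y')$ has weight at least $\Phi\min\{\operatorname{vol}(Y),\operatorname{vol}(Y')\}$. Then the second largest eigenvalue of its random walk is at most $1-\Phi^2/2$.
\end{lemma}

We use the container theorem of~\cite{BMS,ST} in the weighted form of Nenadov and Pham.

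\begin{theorem}[{\cite[Theorem~1.1]{NP}}]\label{thm:cont}
For all $r\in\mathbb N$ and $C,\gamma>0$ there is $C'$ such that the following holds. Let $\mathcal H$ be an $r$-uniform hypergraph on $n$ vertices and let $0<\varphi\le1$. Let $e$ be a random edge of $\mathcal H$, with any distribution such that $\PP[X\subseteq e]\le C\varphi^{|X|-1}/n$ for all nonempty $X$. Then for every independent set $I$ there are $F\subseteq I$ with $|F|\le C'\varphi n$ and a set $Y$, depending only on $F$, such that $I\subseteq Y\cup F$ and $\PP[e\subseteq Y]<\gamma$.
\end{theorem}

The last two tools are needed only for Theorem~\ref{thm:univ}.

\begin{lemma}[\cite{BKS}]\label{lem:dfs}
If an $N$-vertex graph has an edge between any two disjoint sets of size $k$, then it has a path with at least $N-2k$ vertices.
\end{lemma}

\begin{lemma}[\cite{Mont}, Montgomery's template]\label{lem:template}
For all large $m$ there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup R$, where $|X|=3m$ and $|Y|=|R|=2m$, such that for every $R'\subseteq R$ of size $m$ there is a perfect matching between $X$ and $Y\cup R'$.
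\end{lemma}

\section{Counting cycles}\label{sec:count}
From now on, $G$ is an $(n,d,\lambda)$-graph on $V$ satisfying~\eqref{eq:hyp}. Since $\lambda\ge1$, this forces $n^{\ell-2}\ge1/\eps$. Decreasing $\eps$ at the end therefore disposes of small $n$, and we may assume
\[
1/n\ll\eps\ll1/K\ll\delta\ll\kappa,\,1/\ell,
\]
where $0<\kappa\le1$ is the parameter of Theorem~\ref{thm:absorbing}. Implied constants depend only on $\ell$. Put
\begin{gather*}
p=d/n,\qquad a=\lfloor\ell/2\rfloor,\qquad b=\ell-a,\qquad D=d^\ell/n,\qquad \beta=1/(20\ell),\\
\rho=(\eps p)^{1/(\ell-2)},\qquad \eta=\eps^{1/(3\ell)},\qquad \zeta=d^{-1/3},\qquad \sigma=\rho^{1/(10\ell^2)},\qquad \tau=\sigma^\ell.
\end{gather*}
Then~\eqref{eq:hyp} says that $\lambda\le\rho d$. We have
\begin{equation}\label{eq:par}
\rho^2d\ge\tfrac12,\qquad d\ge\tfrac12n^{2/\ell},\qquad \sigma\ge n^{-1/(10\ell^2)},\qquad \zeta\le n^{-1/(2\ell)}.
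\end{equation}
For $d\le n/2$, the first inequality follows from the trace bound $nd\le d^2+n\lambda^2$. For $d>n/2$ it holds because $n$ is large. The others follow from it and from $p\ge\rho^{\ell-2}$. Moreover, $\rho\le\min\{\eta,\tau/2\}$, and $\sigma\log^2(1/\rho)$ tends to $0$ with $\eps$, uniformly in $n$.

Let $P$ be the adjacency matrix divided by $d$, and put
\[
\Pi=\sum_{j=1}^aP^j,\qquad \theta_j=\frac1n+\frac{\rho^{2j-2}}d.
\]
We call $v$ \emph{$\alpha$-anchored in $W$} if, with probability at least $\alpha$, a random $a$-walk from $v$ has all its vertices after the first in $W$. If every vertex has at least $\alpha d$ neighbors in $W$, then every vertex is $\alpha^a$-anchored in $W$.

\begin{lemma}\label{lem:walk}
The following statements hold.
\begin{enumerate}
\item For $j\ge1$, the entries of $P^j$ are at most $\min\{1/d,\,1/n+\rho^{j-2}/d\}$. For $j\ge\ell$ they equal $(1\pm\eps)/n$.
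\item If $Z\subseteq V$ and $\omega>0$ satisfy $\omega\ge2a|Z|/n$, then at most $4a^2\rho^2|Z|/\omega^2$ vertices $v$ have $\Pi(v,Z)\ge\omega$.
\item If $|W|\ge\gamma n$ and $\eps\ll\gamma$, then all but at most $\rho n$ vertices are $(\gamma^a/2)$-anchored in $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $P=J/n+P_0$, where $J$ is the all-ones matrix. Then $\|P_0\|\le\rho$, $P^j=J/n+P_0^j$, and the columns of $P_0$ have squared norm at most $1/d$. So the entries of $P_0^j$ have absolute value at most $\rho^{j-2}/d$ for $j\ge2$. Together with the trivial bound $1/d$, this gives (i).

The vector $\Pi\mathbf 1_Z$ is within Euclidean distance $a\rho\sqrt{|Z|}$ of the constant $a|Z|/n$, which gives (ii).

For (iii), we may assume $|W|=\gamma n$. Let $f_0=1$ and $f_{j+1}=P(\mathbf 1_Wf_j)$. In the $L^2$ norm of the uniform probability measure on $V$, we have $\|f_{j+1}-\gamma^{j+1}\|\le\|f_j-\gamma^j\|+\rho$. Hence $f_a<\gamma^a/2$ at no more than $4a^2\rho^2\gamma^{-2a}n\le\rho n$ vertices.
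\end{proof}

Fix $u,v\in V$, possibly equal, and give weight $1/D$ to each $\ell$-walk $x_0\dots x_\ell$ from $u$ to $v$. Its \emph{left half} is the $a$-walk $x_0\dots x_a$, and its \emph{right half} is the $(b-1)$-walk $x_\ell\dots x_{a+1}$. An $a$-walk from $u$ is \emph{heavy} if the $\ell$-walks with this left half have total weight more than $2d^{-a}$. Heavy right halves are defined in the same way, with $2d^{-(b-1)}$.

An $\ell$-walk is \emph{proper} if neither half is heavy and its vertices are distinct, except that $x_0=x_\ell$ when $u=v$. Let $w_{u,v}(W)$ be the weight of the proper walks whose inner vertices all lie in $W$.

\begin{lemma}\label{lem:close}
The following statements hold for all $u,v\in V$.
\begin{enumerate}
\item Let $\mathcal F$ and $\mathcal G$ be families of $a$-walks from $u$ and of $(b-1)$-walks from $v$, of probabilities $f$ and $g$. The $\ell$-walks with left half in $\mathcal F$ and right half in $\mathcal G$ have weight $fg\pm\eta$.
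\item The $\ell$-walks with a forbidden repetition of a vertex have weight at most $\eta$.
\item If $u$ and $v$ are $\alpha$-anchored in $W$, then $w_{u,v}(W)\ge\alpha^2-6\eta$.
\item The proper walks with a given inner vertex $z$ have weight at most $2\Pi(u,z)+2\Pi(v,z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat f(y)$ be the probability that a random $a$-walk from $u$ lies in $\mathcal F$ and ends at $y$, and define $\hat g$ similarly. The weight in (i) is $n\langle\hat f,P\hat g\rangle=fg+n\langle\hat f,P_0\hat g\rangle$. We have $\|\hat f\|^2\le P^{2a}(u,u)\le\theta_a$, and likewise $\|\hat g\|^2\le\theta_{b-1}$. Since $n\theta_j=1+\eps\rho^{2j-\ell}$, the error is at most
\[
\rho\sqrt{(1+\eps\rho^{2a-\ell})(1+\eps\rho^{2b-2-\ell})}\le\sqrt{\rho^2+3\eps}\le\eta.
\]
Here we used that both exponents of $\rho$ are at least $-2$ and that their sum is $-2$.

If $x_i=x_{i+j}$ with $1\le j<\ell$, the walk consists of an $(\ell-j)$-walk from $u$ to $v$ with a closed $j$-walk inserted. For fixed $i$ and $j$, such walks have weight at most
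\[
n\Big(\frac1n+\frac{\rho^{j-2}}d\Big)\Big(\frac1n+\frac{\rho^{\ell-j-2}}d\Big)\le\frac1n+\frac2{\rho d}+\frac{\eps}{\rho^2d}\le3\eps.
\]
Summing over $i$ and $j$ gives (ii).

If the heavy left halves have probability $f$, then $2f\le f+\eta$ by (i). So the walks with a heavy left half have weight at most $2\eta$, and the same holds on the right. Thus the improper walks have weight at most $5\eta$, and (iii) follows from (i).

Finally, the proper walks with $x_j=z$ have weight at most $2P^j(u,z)$ if $j\le a$, and at most $2P^{\ell-j}(v,z)$ otherwise. This gives (iv).
\end{proof}

\begin{lemma}[Linking lemma]\label{lem:link}
Let $(u_i,v_i)$, $i\in[m]$, be pairs of vertices outside a set $W$, where $u_i=v_i$ is allowed and each vertex lies in at most $100$ pairs. Suppose that $w_{u_i,v_i}(W)\ge\xi$ for all $i$ and that $\max\{m/n,\rho\}\le\xi/(100\ell^2)$. Then there are proper $\ell$-walks from $u_i$ to $v_i$, $i\in[m]$, whose sets of inner vertices are disjoint subsets of $W$.
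\end{lemma}
\begin{proof}
We check the condition of Lemma~\ref{lem:haxell}. Let $\emptyset\ne J\subseteq[m]$ and $|Z|\le2\ell|J|$. If $w_{u_i,v_i}(W\setminus Z)=0$, then by Lemma~\ref{lem:close}(iv) some $x\in\{u_i,v_i\}$ has $\Pi(x,Z)\ge\xi/4$. By Lemma~\ref{lem:walk}(ii), this happens for at most $100\cdot64a^2\rho^2|Z|/\xi^2<|J|$ indices $i$.
\end{proof}

Next we discard cycles that cause large codegrees. A closed $\ell$-walk is \emph{typical} if it is a cycle and $P^j(x_i,x_{i+j})\le K\theta_j$ for all $i$ and all $1\le j\le a$, with indices modulo $\ell$. Let $E_0$ be the set of vertices $v$ such that the atypical closed $\ell$-walks starting at $v$ have weight more than $K^{-1/2}$.

\begin{lemma}\label{lem:typ}
The following statements hold.
\begin{enumerate}
\item At most $\ell^2d^\ell/K$ closed $\ell$-walks are atypical. Consequently, $|E_0|\le\ell^2K^{-1/2}n$.
\item Let $m\in\{a,b\}$. At most $\zeta d^{\ell-m+1}/n$ typical walks have prescribed vertices in $m$ given cyclically consecutive positions and in one further given position.
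\item At most $\zeta D$ typical walks have prescribed vertices in two given positions.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\le a$, a random $j$-walk from $v$ ends at a vertex $y$ with $P^j(v,y)>K\theta_j$ with probability at most $P^{2j}(v,v)/(K\theta_j)\le1/K$. By Lemma~\ref{lem:close}(i),(ii) and rotational symmetry, at most $(\ell a(1/K+\eta)+\eta)d^\ell$ closed walks are atypical. This gives (i).

In (ii), it remains to choose two walks with prescribed ends and lengths $i,j\ge1$, where $i+j=\ell-m+1\in\{a+1,b+1\}$. In particular, $i,j\le a+1$. Put $i'=\min\{i,a\}$ and $j'=\min\{j,a\}$, so that $i'+j'\ge a+1$. Typicality leaves at most $K\theta_{i'}d^i$ choices for the first walk; when $i=a+1$, we first choose one step freely. The same holds for the second walk. Now (ii) follows from
\[
K^2n\theta_{i'}\theta_{j'}\le K^2\Big(\frac3d+\frac{\eps\rho^{2a-\ell}}d\Big)\le K^2\Big(\frac3d+\frac1{\rho d}\Big)\le\frac{5K^2}{\sqrt d}\le\zeta.
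\]
For (iii), take $a$ consecutive positions that include the first given position but not the second. They can be filled in at most $d^{a-1}$ ways, and (ii) applies to each.
\end{proof}

\section{Random subsets}\label{sec:random}
We call a set $W'$ \emph{$q$-rich} if the following holds for every $L\subseteq V\setminus E_0$ with $|L|\ge\tau n$ and every $W\subseteq W'$ with $|W|\ge\beta qn$: some $\ell$-cycle has one vertex in $L$ and all its other vertices in $W$. This property replaces the spectral gap of the random sets in~\cite{CCHZ}.

\begin{lemma}\label{lem:rich}
Let $\sigma\le q\le1$ and $V'\subseteq V$. A $q$-random subset $W'$ of $V'$ is $q$-rich with probability at least $1-1/n$.
\end{lemma}
\begin{proof}
Fix $L\subseteq V\setminus E_0$ of size $\lceil\tau n\rceil$, and let $Z=\{z:\Pi(z,L)\ge2a|L|/n\}$. By Lemma~\ref{lem:walk}(ii), $|Z|\le\rho^2n/\tau\le\rho n$. Let $\cC$ be the set of closed $\ell$-walks that start in $L$, are proper and typical, and have no inner vertex in $Z$. By Lemma~\ref{lem:close}(i), $|\cC|\le2|L|D$.

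Put $\alpha=(\beta/5)^a/2$, and let $Y\subseteq V$ have size at least $\beta n/4$. By Lemma~\ref{lem:walk}(iii), at least half of the vertices of $L$ are $\alpha$-anchored in $Y\setminus Z$. As $L$ avoids $E_0$, Lemma~\ref{lem:close}(iii) shows that at least
\[
\tfrac12|L|(\alpha^2-6\eta-K^{-1/2})D\ge\tfrac14\alpha^2|L|D
\]
members of $\cC$ have all their inner vertices in $Y$. In particular, $|\cC|\ge\alpha^2|L|D/4$. If $e$ is the set of inner vertices of a uniformly random member of $\cC$, then
\begin{equation}\label{eq:super}
\PP[e\subseteq Y]\ge\alpha^2/8\qquad\text{whenever }|Y|\ge\beta n/4.
\end{equation}

By Lemma~\ref{lem:close}(iv) and the choice of $Z$, we have $\PP[z\in e]=O(1/n)$ for every $z$. Put $\varphi=n^{-2/(5\ell^2)}$. For distinct $z,z'$, Lemma~\ref{lem:typ}(iii) and~\eqref{eq:par} give
\[
\PP[z,z'\in e]=O\big(\zeta/(\tau n)\big)=O\big(n^{-2/(5\ell)}/n\big)=O(\varphi^{\ell-2}/n).
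\]
So Theorem~\ref{thm:cont} applies with $\gamma=\alpha^2/8$ to the $(\ell-1)$-uniform hypergraph of possible values of $e$. By~\eqref{eq:super}, we obtain $\exp(O(\varphi n\log n))$ sets of size at most $\beta n/3$, such that every independent set lies in one of them.

A set $W$ that violates richness with this $L$ is independent. It then forces $W'$ to meet one of these sets in at least $\beta qn$ vertices. For a fixed set this has probability at most $e^{-\beta qn/3}$, by Lemma~\ref{lem:chernoff}. There are at most $(e/\tau)^{2\tau n}$ choices for $L$. Since $\varphi\log n=o(\sigma)$ and $\tau\log(e/\tau)\le\beta\sigma/20$, a union bound completes the proof.
\end{proof}

\section{The absorber}\label{sec:abs}
We say that a vertex set \emph{has a factor} if it induces a graph with a $C_\ell$-factor. Throughout this section, $W_0$ is a given set of at most $\delta n$ vertices, which the absorber must avoid.

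\subsection{An expander of paths}
Let $\cA$ and $\cB$ be the sets of walks with $a$ and with $b$ vertices, respectively. We regard them as disjoint even when $a=b$, and we call their members \emph{states}. Let $\mu$ be the measure that is the uniform probability measure on each of $\cA$ and $\cB$. Thus a state with $m$ vertices has measure $1/(nd^{m-1})$. A \emph{bridge} for $S\in\cA$ and $T\in\cB$ is a set $I$, disjoint from $S\cup T$, such that both $I$ and $I\cup S\cup T$ have factors.

\begin{lemma}\label{lem:bridge}
There are an integer $t=O(\log(1/\rho))$, a set $\Omega$ of states, and numbers $h(S,z)\ge0$ for states $S$ and vertices $z$, with the following properties.
\begin{enumerate}
\item The states outside $\Omega$ have total measure at most $32\ell\delta$, and those in $\Omega$ avoid $W_0$.
\item $h(S,z)=O(t\zeta)$, $\ \sum_zh(S,z)=O(t)$, and $\sum_S\mu(S)h(S,z)=O(t/n)$.
\item For any vertex-disjoint $S\in\cA\cap\Omega$ and $T\in\cB\cap\Omega$, there is a random set $I\subseteq V\setminus W_0$ of size at most $\ell t$ that is a bridge for $S,T$ with probability $1-o(1)$ and satisfies $\PP[z\in I]\le h(S,z)+h(T,z)$ for all $z$.
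\end{enumerate}
\end{lemma}
\begin{proof}
Join $S=(x_1,\dots,x_a)\in\cA$ and $T=(x_{a+1},\dots,x_\ell)\in\cB$ by an edge of weight $d^{-\ell}$ if $x_\ell x_1\dots x_\ell$ is a closed walk in $G$. For $\mathcal F\subseteq\cA$ and $\mathcal G\subseteq\cB$, we claim that the weight between them is
\begin{equation}\label{eq:mix}
e(\mathcal F,\mathcal G)=\mu(\mathcal F)\mu(\mathcal G)\pm2\eta.
\end{equation}
Let $f(x)$ be the proportion of states of $\cA$ starting at $x$ that lie in $\mathcal F$. Let $g(v)$ be the proportion of states of $\cB$ ending at $v$ that lie in $\mathcal G$. Applying Lemma~\ref{lem:close}(i) at $v=x_\ell$ gives $e(\mathcal F,\mathcal G)=\frac1n\sum_v(Pf)(v)g(v)\pm\eta$. The functions $f,g$ have means $\mu(\mathcal F),\mu(\mathcal G)$, so~\eqref{eq:mix} follows from $\|P_0\|\le\rho\le\eta$.

\emph{Passing to an expander.} Delete all edges that correspond to atypical walks, that touch a state meeting $W_0$, or that touch a state $S$ of weighted degree more than $2\mu(S)$. By Lemma~\ref{lem:typ}(i) and~\eqref{eq:mix}, these three types have weight at most $\ell^2/K$, $\ell\delta+4\eta$ and $8\eta$. So the remaining weights satisfy $e'(\mathcal F,\mathcal G)\ge\mu(\mathcal F)\mu(\mathcal G)-2\ell\delta$. If a set $X$ of states has measure $x\le3/2$, it follows that
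\[
e'(X,X^c)\ge x-x^2/2-4\ell\delta\ge x/4-4\ell\delta.
\]
Choose $X$ maximal under inclusion subject to $\mu(X)\le3/2$ and $e'(X,X^c)\le\mu(X)/8$. Then $\mu(X)\le32\ell\delta$. Put $\Omega=X^c$. By maximality,
\[
e'(Y,\Omega\setminus Y)>\mu(Y)/8\qquad\text{for all nonempty }Y\subseteq\Omega\text{ with }\mu(Y)\le1.
\]
Hence each $S\in\Omega$ has degree between $\mu(S)/8$ and $2\mu(S)$ in the graph induced on $\Omega$. In particular, (i) holds. Also, Lemma~\ref{lem:cheeger} applies to this graph with $\Phi=1/16$.

\emph{The random walk.} Let $Q$ be the transition matrix of the random walk on $\Omega$. Let $\pi$ be proportional to the degrees, with mass one on each side. Then $\mu/16\le\pi\le32\mu$ on $\Omega$. An edge $ST$ has weight $p^{-2}\mu(S)\mu(T)$, so $Q(S,T)\le128p^{-2}\pi(T)$. The graph is bipartite, so all eigenvalues of $Q$ other than $\pm1$ have absolute value at most $1-1/512$. For $S,T$ on opposite sides and odd $j\ge3$, separating the first and last steps gives
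\[
\Big|\frac{Q^j(S,T)}{\pi(T)}-1\Big|\le128p^{-2}(1-1/512)^{j-2}.
\]
As $p\ge\rho^{\ell-2}$, there is an odd $t_0=O(\log(1/\rho))$ such that this is at most $1/2$ for all odd $j\ge t_0$. Put $t=3t_0$.

For $S\in\Omega$, let $h(S,z)$ be three times the expected number of times $1\le i\le t$ at which the walk from $S$ is in a state containing $z$. Put $h(S,z)=0$ for $S\notin\Omega$. By Lemma~\ref{lem:typ}(ii),
\begin{equation}\label{eq:fresh}
\text{a step from any state reaches a state containing }z\text{ with probability at most }8\ell\zeta.
\end{equation}
This gives the first bound in (ii), and the second is clear. A walk started from $\pi$ on one side has law $\pi$ on one of the sides at every time. Since $\mu/16\le\pi\le32\mu$, the third bound follows.

\emph{Bridges.} Let $Y_0,\dots,Y_t$ be the walk from $Y_0=S$ conditioned on $Y_t=T$, and put $I=Y_1\cup\dots\cup Y_{t-1}$. For $i\in\{0,t_0,2t_0\}$, consider the joint law of $(Y_0,\dots,Y_i)$ and $(Y_t,\dots,Y_{i+t_0})$. By reversibility, its density with respect to two independent unconditioned walks from $S$ and $T$ is
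\[
\frac{Q^{t_0}(Y_i,Y_{i+t_0})}{\pi(Y_{i+t_0})}\cdot\frac{\pi(T)}{Q^t(S,T)}\le3.
\]
Any two times avoid one of the three open intervals $(i,i+t_0)$. This gives the bound on $\PP[z\in I]$. By~\eqref{eq:fresh} and $S\cap T=\emptyset$, it also shows that two of the states $Y_0,\dots,Y_t$ intersect with probability $O(t^2\zeta)=o(1)$.

If the states are pairwise disjoint, then $Y_1Y_2,\dots,Y_{t-2}Y_{t-1}$ form a factor of $I$, and $Y_0Y_1,\dots,Y_{t-1}Y_t$ form a factor of $I\cup S\cup T$.
\end{proof}

\subsection{Switchers}
A \emph{switcher} for distinct vertices $u,u'$ is a set $I$, containing neither of them, such that both $I\cup\{u\}$ and $I\cup\{u'\}$ have factors.

\begin{lemma}\label{lem:switch}
There are a set $U\subseteq V\setminus(W_0\cup E_0)$ with $|U|\ge n/2$, a set of ordered pairs of distinct vertices called \emph{friendly}, and a nonnegative $V\times V$ matrix $H$, with the following properties.
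\begin{enumerate}
\item For each $u\in U$, the pair $(u,u')$ is friendly for all but at most $n/(10\ell)$ vertices $u'$.
\item The entries of $H$ are $O(t\zeta)$, and its row and column sums are $O(t)$.
\item For each friendly pair $(u,u')$, there is a random set $I\subseteq V\setminus W_0$ of size at most $s:=6\ell t+3\ell$ that is a switcher for $u,u'$ with probability $1-o(1)$ and satisfies $\PP[z\in I]\le H(u,z)+H(u',z)$ for all $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given a walk $x_0\dots x_{3\ell}$, cut each of $x_0\dots x_{3\ell-1}$ and $x_1\dots x_{3\ell}$ into three blocks of $\ell$ vertices. Cut each block into a state of $\cA$ followed by a state of $\cB$. Call the walk \emph{good} if it is a path and all twelve states lie in $\Omega$. By Lemma~\ref{lem:bridge}(i), at most a $200\ell\delta$ proportion of all $3\ell$-walks are not good.

Call $(u,u')$ friendly if at least half of the $3\ell$-walks from $u$ to $u'$ are good. By Lemma~\ref{lem:walk}(i), at most $500\ell\delta n^2$ pairs are not friendly. So the set $U$ of vertices outside $W_0\cup E_0$ that satisfy (i) has size at least $n/2$.

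For a friendly pair, choose a uniformly random good walk from $u$ to $u'$. For its six blocks, independently choose the random sets of Lemma~\ref{lem:bridge}(iii). Let $I$ be the union of these sets and the inner vertices of the walk. With probability $1-o(1)-O(t^2\zeta)$, the six sets are bridges that avoid the walk and each other. In that case $I\cup\{u\}$ has a factor: take the three blocks of $x_0\dots x_{3\ell-1}$ with their bridges, and the other three bridges on their own. Symmetrically, $I\cup\{u'\}$ has a factor.

To define $H$, take a random $2\ell$-walk $y_0\dots y_{2\ell}$ from $u$ and put
\[
H(u,z)=3\,\EE\Big[|\{1\le j\le2\ell:y_j=z\}|+\sum_Sh(S,z)\Big].
\]
Here $S$ runs over the $O(1)$ occurrences of states as subwalks of this walk, read in either direction. If $u$ is uniformly random, each such state has law $\mu$ on its side. Thus (ii) follows from Lemma~\ref{lem:bridge}(ii).

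By Lemma~\ref{lem:walk}(i), the first $2\ell$ steps of our random good walk have density at most $2(1+\eps)/(1-\eps)\le3$ with respect to a random walk from $u$. The same holds for the last $2\ell$ steps, read backwards from $u'$. Each inner vertex and each of the twelve states lies in one of these two parts. This proves the bound in (iii).
\end{proof}

\subsection{The absorbing structure}
\begin{lemma}\label{lem:absorber}
There are a set $A\subseteq V\setminus W_0$ with $|A|\le\delta n$, disjoint sets $R_1,R_2\subseteq A$, and a set $E\supseteq E_0$ with $|E|\le2\ell^2K^{-1/2}n$, such that the following hold.
\begin{enumerate}
\item If $R'\subseteq R_1\cup R_2$ and $\ell$ divides $|A\setminus R'|$, then $A\setminus R'$ has a factor.
\item $R_1$ is $\sigma$-rich and $|R_1|\ge\sigma n/3$.
\item $w_{v,v}(R_2)\ge\xi:=4^{-a-2}\sigma^{\ell-1}$ for all $v\notin E$.
\end{enumerate}
\end{lemma}
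\begin{proof}
Let $E$ consist of $E_0$ and the vertices that are not $2^{-a-1}$-anchored in $U$. Lemmas~\ref{lem:walk}(iii) and~\ref{lem:typ}(i) bound its size. Put $C_0=50\ell4^\ell$. Choose disjoint random subsets $R_1,R_2,Y,\Lambda_0$ of $U$ with probabilities $\sigma,\sigma,7\sigma,C_0\sigma$, and let $\Lambda$ be their union.

By Lemmas~\ref{lem:chernoff} and~\ref{lem:rich}, the following hold with high probability:
\begin{itemize}[nolistsep]
\item $\sigma n/3\le|R_1|,|R_2|\le1.1\sigma n$, $\ |Y|\ge3\sigma n$, and $|\Lambda_0|\ge0.45C_0\sigma n$;
\item $R_1$ is $\sigma$-rich and $\Lambda_0$ is $C_0\sigma$-rich;
\item for each $u\in U$, at most $C_0\sigma n/(5\ell)$ pairs $(u,u')$ with $u'\in\Lambda_0$ are not friendly;
\item for all $u,z\in V$,
\begin{equation}\label{eq:load}
\sum_{z'\in\Lambda}H(u,z')=O(\sigma t)\qquad\text{and}\qquad\sum_{u'\in\Lambda}H(u',z)=O(\sigma t).
\end{equation}
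\end{itemize}
In~\eqref{eq:load} the summands are $O(t\zeta)$, so each bound fails with probability $\exp(-\Omega(\sigma/\zeta))=o(1/n)$.

For $v\notin E$, Lemma~\ref{lem:close}(iii) gives $\EE\,w_{v,v}(R_2)\ge2\xi$. Adding or removing a vertex $z$ changes $w_{v,v}(R_2)$ by at most $4\Pi(v,z)$, and $\sum_z\Pi(v,z)^2\le a^2/d$. By Lemma~\ref{lem:mcd} and~\eqref{eq:par}, (iii) fails at $v$ with probability $\exp(-\Omega(\xi^2d))=o(1/n)$. Fix an outcome with all these properties.

Put $R=R_1\cup R_2$. Form a list of length $2|R|$ that alternates between the vertices of $R$ and distinct vertices of $Y$. Let $\mathcal T$ be the family of $\ell$-sets contained in $2\ell$ consecutive places of the list. Then $|\mathcal T|\le5\cdot4^\ell\sigma n$, and each vertex lies in $O(1)$ members of $\mathcal T$.

For each $e\in\mathcal T$, we greedily choose an $\ell$-cycle $C_e$ in $\Lambda_0$, disjoint from the earlier ones, such that all pairs in $e\times V(C_e)$ are friendly. At least $(0.45-0.2-0.1)C_0\sigma n$ vertices are available at every step. So richness, with $L$ and $W$ both equal to the available set, provides $C_e$. Match the vertices of $e$ to those of $C_e$. This gives friendly pairs $(u_i,u_i')$ in $\Lambda$, with each vertex in $O(1)$ pairs.

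Let $I_i$ be the random set of Lemma~\ref{lem:switch}(iii) for $(u_i,u_i')$. By the first bound in~\eqref{eq:load}, it is a switcher avoiding $\Lambda$ with probability at least $1/2$. If $J$ is a nonempty set of indices and $|Z|\le2s|J|$, the second bound gives
\[
\sum_{i\in J}\PP[I_i\cap Z\ne\emptyset]=O(\sigma t|Z|)=O(\sigma t^2|J|)<|J|/2.
\]
So some pair with index in $J$ has a switcher of size at most $s$ avoiding $W_0\cup\Lambda\cup Z$. By Lemma~\ref{lem:haxell}, all the pairs have disjoint switchers of size at most $s$ outside $W_0\cup\Lambda$.

Let $A_e$ be the union of $V(C_e)$ and the $\ell$ switchers belonging to $e$. Adding to each switcher its vertex of $C_e$ shows that $A_e$ has a factor. Adding to each switcher its vertex of $e$, and using the cycle $C_e$, shows that $A_e\cup e$ has a factor. Let $A$ consist of the list and all the sets $A_e$. Then $|A|=O(\sigma tn)\le\delta n$.

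Finally, let $R'$ be as in (i). The number of list vertices outside $R'$ is divisible by $\ell$, so we can split them into consecutive groups of $\ell$. No two adjacent places of the list belong to $R'$, so every group is in $\mathcal T$. Taking factors of $A_e\cup e$ for these groups, and of $A_e$ for all other $e\in\mathcal T$, proves (i).
\end{proof}

\section{Cycle factors}\label{sec:iter}
We prove the following statement, which gives Theorem~\ref{thm:factor} on taking $X=V\setminus A^*$.

\begin{theorem}\label{thm:absorbing}
For all $\ell\ge3$ and $0<\kappa\le1$ there is $\eps>0$ such that every $(n,d,\lambda)$-graph satisfying~\eqref{eq:hyp} has a set $A^*$ of at most $\kappa n$ vertices with the following property. If $X\subseteq V\setminus A^*$ and $\ell$ divides $|A^*\cup X|$, then $A^*\cup X$ has a factor.
\end{theorem}

\subsection{Covering the exceptional vertices}
\begin{lemma}\label{lem:except}
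There is a set $W_0$ with $|W_0|\le\delta n$ such that every set $X$ with $|X|\le2\ell^2K^{-1/2}n$ can be covered by at most $|X|$ disjoint $\ell$-cycles in $X\cup W_0$.
\end{lemma}
\begin{proof}
Take disjoint $(\delta/(2\ell))$-random subsets $B_1,\dots,B_\ell$ of $V$. By Lemma~\ref{lem:chernoff}, we may assume that their union $W_0$ has size at most $\delta n$ and that every vertex has at least $\delta d/(4\ell)$ neighbors in each of them. So all vertices are $\alpha$-anchored in each $B_j$, where $\alpha=(\delta/(4\ell))^a$.

Put $X_1=X$ and $X_{j+1}=\{v\in X_j:\Pi(v,X_j)\ge\alpha^2/16\}$. Lemma~\ref{lem:walk}(ii) gives $|X_{j+1}|\le\rho|X_j|$. Hence $|X_\ell|\le\rho^{\ell-2}n=\eps d$. The entries of $\Pi$ are at most $a/d$, so $X_{\ell+1}=\emptyset$.

By Lemma~\ref{lem:close}(iii),(iv), every $v\in X_j\setminus X_{j+1}$ has $w_{v,v}(B_j\setminus X_j)\ge\alpha^2/2$. For $j=\ell,\ell-1,\dots,1$ in turn, use Lemma~\ref{lem:link} to cover the still uncovered vertices of $X_j$, which lie outside $X_{j+1}$, by cycles with inner vertices in $B_j\setminus X_j$. The earlier cycles lie in $X_{j+1}\cup B_{j+1}\cup\dots\cup B_\ell$, so they avoid $B_j\setminus X_j$. Thus all the cycles are disjoint.
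\end{proof}

\subsection{Cover-down lemma}
\begin{lemma}\label{lem:cover}
Let $q\ge\sigma$, let $W$ be $q$-rich with $|W|\ge qn/3$, and let $X\subseteq V\setminus(E_0\cup W)$ have size at most $4\beta qn$.
\begin{enumerate}
\item There are disjoint $\ell$-cycles in $X\cup W$ that cover all but fewer than $\tau n$ vertices of $X$.
\item If $W\cap E_0=\emptyset$, there are disjoint $\ell$-cycles in $X\cup W$ that cover all but at most $2\beta qn$ vertices of $X\cup W$.
\end{enumerate}
\end{lemma}
\begin{proof}
While at least $\tau n$ vertices of $X$ are uncovered, use richness to cover one of them together with $\ell-1$ unused vertices of $W$. This is possible because at least $qn/3-4\ell\beta qn\ge\beta qn$ vertices of $W$ remain unused throughout. This proves (i).

For (ii), note that $\beta q\ge\tau$. So as long as at least $\beta qn$ vertices of $W$ are unused, richness gives a further cycle among them. At the end, at most $\tau n+\beta qn\le2\beta qn$ vertices are uncovered.
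\end{proof}

\subsection{Proof of Theorem~\ref{thm:absorbing}}
\begin{proof}
Take $W_0$ from Lemma~\ref{lem:except}, and then $A,R_1,R_2,E$ from Lemma~\ref{lem:absorber}. Cover $E\setminus A$ by Lemma~\ref{lem:except}, and let $A'$ be the vertex set of these cycles. Then $A'\cap A=\emptyset$ and $|A'|\le\delta n$. The set $V'=V\setminus(A\cup A')$ avoids $E$ and has size at least $n/2$.

We now choose the vortex. Put $q_i=\kappa2^{-i-1}$, and let $N$ be the largest integer with $q_N\ge\sigma$. Take disjoint $q_i$-random subsets $W_i$ of $V'$ for $1\le i\le N$. As $N=O(\log n)$, Lemmas~\ref{lem:chernoff} and~\ref{lem:rich} allow us to assume that each $W_i$ is $q_i$-rich and that $q_in/3\le|W_i|\le1.1q_in$. Put
\[
A^*=A\cup A'\cup W_1\cup\dots\cup W_N.
\]
Then $|A^*|\le2\delta n+0.55\kappa n\le\kappa n$.

Let $X$ be as in the theorem. By Lemmas~\ref{lem:walk}(iii) and~\ref{lem:close}(iii), every set of at least $2\beta q_0n$ vertices contains an $\ell$-cycle. So we can remove disjoint cycles from $X$ until a set $X_0$ of size at most $2\beta q_0n$ remains. Suppose that the uncovered part $X_{i-1}$ of $X\cup W_1\cup\dots\cup W_{i-1}$ has size at most $2\beta q_{i-1}n=4\beta q_in$. Applying Lemma~\ref{lem:cover}(ii) to $X_{i-1}$ and $W_i$ leaves a set $X_i$ of size at most $2\beta q_in$. We arrive at a set $X_N\subseteq V'$ with $|X_N|\le4\beta\sigma n$.

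Apply Lemma~\ref{lem:cover}(i) to $X_N$ and $R_1$. Fewer than $\tau n$ vertices of $X_N$ stay uncovered, and each of them has $w_{v,v}(R_2)\ge\xi$ by Lemma~\ref{lem:absorber}(iii). Since $\rho\le\tau=O(\sigma\xi)$, Lemma~\ref{lem:link} covers them all using the second reservoir $R_2$.

The uncovered part of $A^*\cup X$ is now $A\setminus R'$ for some $R'\subseteq R_1\cup R_2$, and its size is divisible by $\ell$. It has a factor by Lemma~\ref{lem:absorber}(i).
\end{proof}

\section{Arbitrary 2-factors}\label{sec:univ}
Condition~\eqref{eq:hyp} reads $(\lambda/d)^{\ell-2}\le\eps p$. So it remains true when $\ell$ is replaced by a larger integer, and we may apply the preceding results to any bounded length $j\ge\ell$. As in~\cite{HKMP}, we treat short and long cycles separately. First we deal with graphs that are not spanning.

\begin{lemma}\label{lem:almost}
Let $\eps\ll\gamma$, and let $F$ be a disjoint union of paths and of cycles of length at least $\ell$. If $|W|\ge|V(F)|+\gamma n$, then $G[W]$ contains $F$.
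\end{lemma}
\begin{proof}
Embedding components one at a time, we may assume that $F$ is connected, with $k$ vertices. Fix $W'\subseteq W$ of size $\lceil\gamma n/2\rceil$. By Lemma~\ref{lem:walk}(iii), at least $k+\gamma n/3$ vertices of $W\setminus W'$ are $\frac12(\gamma/2)^a$-anchored in $W'$. Since $\|P_0\|\le\rho$, any two disjoint sets of more than $\rho n$ vertices are joined by an edge. So Lemma~\ref{lem:dfs} gives a path on $k$ of these anchored vertices.

If $F$ is a cycle, take a subpath with $k-\ell$ edges, which is a single vertex when $k=\ell$. By Lemma~\ref{lem:close}(iii), its ends are joined by a proper $\ell$-walk through $W'$.
\end{proof}

For long cycles we use the path absorber of Montgomery~\cite{Mont}; see also~\cite{KO}. A \emph{detour} for a vertex $u$ consists of an odd cycle $uy_0y_1\dots y_{2a-1}$ and of paths of length $\ell$ joining $y_i$ to $y_{-i}$ for $1\le i<a$. Here indices are modulo $2a$, and the inner vertices of the paths are new and distinct. A detour has $g:=2a+(a-1)(\ell-1)\le\ell^2$ vertices other than $u$. Writing $\sim$ for the added paths, the routes
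\[
y_0y_1\sim y_{-1}y_{-2}\sim y_2y_3\cdots\qquad\text{and}\qquad y_0uy_{-1}\sim y_1y_2\sim y_{-2}y_{-3}\cdots
\]
both run from $y_0$ to $y_a$ and cover these $g$ vertices. Only the second uses $u$.

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $F$ be the graph to be embedded. Adding isolated vertices, assume that it has $n$ vertices. If its path components have at least $\ell$ vertices in total, join them into a cycle. Put $M=200\ell^2$, and call a cycle \emph{long} if it has at least $M$ vertices.

\medskip
\emph{Case 1: fewer than $n/2$ vertices of $F$ lie in long cycles.} Then, for some $\ell\le j<M$, at least $n/(3M)$ vertices lie in $j$-cycles. Take $A^*$ from Theorem~\ref{thm:absorbing} for length $j$ and $\kappa=1/(6M)$. Embed all components other than the $j$-cycles in $V\setminus A^*$, by Lemma~\ref{lem:almost}. The unused vertices include $A^*$, and their number is divisible by $j$. So they span a $C_j$-factor.

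\medskip
\emph{Case 2: at least $n/2$ vertices of $F$ lie in long cycles.} Choose $\eps\ll\gamma\ll\alpha\ll1/M$, and put $m=\lfloor\alpha n\rfloor$ and $k=\lfloor\gamma n\rfloor$. Cut the long cycles into \emph{pieces}, which are paths with between $M$ and $2M$ vertices. There are at least $n/(4M)$ pieces. List them cycle by cycle, in cyclic order, and call the first $3m$ \emph{active}. At most one cycle has both active and inactive pieces. Put $k'=(\ell-1)(2k+2)$ if there is such a cycle, and $k'=(\ell-1)2k$ otherwise.

Take the template of Lemma~\ref{lem:template}, and delete vertices of $R$ until $|R|=m+k'$. Identify its class $X$ with the set of active pieces. If the piece $x$ has degree $d_x$ in the template, its \emph{head} consists of its first $d_xg+(d_x-1)(\ell-1)+1$ vertices. This number is at most $M-\ell$.

We mark some paths of length $\ell$ in $F$ as \emph{gaps}. In each of $k$ inactive pieces, the first $2\ell+1$ vertices form two gaps with a common end. If a cycle has both kinds of pieces, we also mark the gap that ends at the first vertex of its first head, and the gap that starts at the last vertex of its last head.

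Let $F^\circ$ be obtained from $F$ by deleting the $k'$ inner vertices of the gaps. Call a component of $F^\circ$ active if it contains a head. The active components are cycles, apart from at most one path, which begins and ends with a head. The inactive components include at least $k$ isolated vertices.

Choose, uniformly at random, disjoint subsets of $V$ to serve as $R$ and $Y$, together with further disjoint sets $W'$, $W''$ and $W_j$, $\ell\le j\le2M$, each of size $\lfloor n/(4M)\rfloor$. By Lemma~\ref{lem:chernoff}, we may assume that every vertex has at least $\alpha d/4$ neighbors in $R$ and at least $d/(10M)$ neighbors in each of the further sets. Since $\alpha\ll1/M$, Lemmas~\ref{lem:close}(iii) and~\ref{lem:link}, applied with the relevant lengths, allow the following three steps.
\begin{enumerate}
\item For each template edge $xu$ with $u\in Y\cup R$, find a cycle of length $2a+1\in\{\ell,\ell+1\}$ through $u$. The other vertices of these cycles are distinct and lie in $W'$.
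\item Using disjoint paths of length $\ell$ through $W''$, complete each cycle to a detour, and join the $d_x$ detours of each piece $x$ in series. Call the resulting structure the \emph{chain} of $x$.
\item Whenever two heads are consecutive in an active component and are joined there by a path of length $j$, join the corresponding ends of their chains by a path of length $j$ through $W_j$. These paths are internally disjoint.
\end{enumerate}
Let $A$ be the set of vertices used outside $Y\cup R$. If exactly one detour in the chain of $x$ passes through its vertex of $Y\cup R$, then the chain becomes a path with as many vertices as the head of $x$. Its ends do not depend on which detour this is. In particular, the active components have $|A|+3m$ vertices in total.

It follows that $V\setminus(A\cup Y\cup R)$ has exactly as many vertices as the inactive components, namely $n-|A|-3m-k'$. Embed these components there, except for $k$ isolated vertices, by Lemma~\ref{lem:almost}. Then place the $k$ isolated vertices on the vertices that remain.

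The ends of all gaps now have images outside $R$, and each is an end of at most two gaps. Since $\gamma\ll\alpha$, Lemmas~\ref{lem:close}(iii) and~\ref{lem:link} fill the gaps with internally disjoint paths through $R$. This leaves a set $R'\subseteq R$ of exactly $m$ unused vertices. Take a perfect matching of the template between $X$ and $Y\cup R'$. In the chain of each $x$, pass through the vertex matched to $x$ and bypass its other template neighbors. This completes a copy of $F$.
\end{proof}

\section{Concluding remarks}\label{sec:conc}
We have shown that, for every odd $\ell$, one copy of $C_\ell$ and a $C_\ell$-factor are forced by the same eigenvalue condition, up to a constant factor. Theorem~\ref{thm:morris} is also known for bijumbled graphs with a minimum degree condition~\cite{Morris}. Our proof uses the spectral norm, and we have not extended it to that setting.

Even cycles may behave differently, since degree of order $n^{2/\ell}$ forces a copy of $C_\ell$ with no spectral assumption~\cite{BS}. Theorem~\ref{thm:factor} gives a factor at this degree when $\lambda=O(\sqrt d)$, and we do not know how far this restriction can be relaxed.

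\begin{question}
Let $\ell\ge4$ be even. Are there $C,\eps>0$ such that every $(n,d,\lambda)$-graph with $\ell\mid n$, $d\ge Cn^{2/\ell}$ and $\lambda\le\eps d$ contains a $C_\ell$-factor?
\end{question}

\begin{thebibliography}{99}\small
\bibitem{ABHKP} P.~Allen, J.~B\"ottcher, H.~H\`an, Y.~Kohayakawa and Y.~Person, Powers of Hamilton cycles in pseudorandom graphs, \emph{Combinatorica} 37 (2017).
\bibitem{Alon} N.~Alon, Explicit Ramsey graphs and orthonormal labelings, \emph{Electron. J. Combin.} 1 (1994).
\bibitem{AK} N.~Alon and N.~Kahale, Approximating the independence number via the $\vartheta$-function, \emph{Math. Program.} 80 (1998).
\bibitem{BMS} J.~Balogh, R.~Morris and W.~Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{BKS} I.~Ben-Eliezer, M.~Krivelevich and B.~Sudakov, The size Ramsey number of a directed path, \emph{J. Combin. Theory Ser. B} 102 (2012).
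\bibitem{BLS} S.~Berger, J.~Lee and M.~Schacht, Odd cycles in subgraphs of sparse pseudorandom graphs, arXiv:1906.05100.
\bibitem{BS} J.~A.~Bondy and M.~Simonovits, Cycles of even length in graphs, \emph{J. Combin. Theory Ser. B} 16 (1974).
\bibitem{CCHZ} Y.~Chen, Y.~Chen, J.~Han and J.~Zhao, Robustness for expander graphs, arXiv:2511.00404.
\bibitem{Dirac} G.~A.~Dirac, Some theorems on abstract graphs, \emph{Proc. London Math. Soc.} (3) 2 (1952).
\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.
\bibitem{FHMV} A.~Ferber, J.~Han, D.~Mao and R.~Vershynin, Hamiltonicity of sparse pseudorandom graphs, \emph{Combin. Probab. Comput.} 34 (2025).
\bibitem{HKMP} J.~Han, Y.~Kohayakawa, P.~Morris and Y.~Person, Finding any given 2-factor in sparse pseudorandom graphs efficiently, \emph{J. Graph Theory} 96 (2021).
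\bibitem{Haxell} P.~E.~Haxell, A condition for matchability in hypergraphs, \emph{Graphs Combin.} 11 (1995).
\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008).
\bibitem{KKO} F.~Knox, D.~K\"uhn and D.~Osthus, Edge-disjoint Hamilton cycles in random graphs, \emph{Random Structures Algorithms} 46 (2015).
\bibitem{Kriv} M.~Krivelevich, Triangle factors in random graphs, \emph{Combin. Probab. Comput.} 6 (1997).
\bibitem{KS} M.~Krivelevich and B.~Sudakov, Pseudo-random graphs, in \emph{More Sets, Graphs and Numbers}, Springer, 2006.
\bibitem{KSS} M.~Krivelevich, B.~Sudakov and T.~Szab\'o, Triangle factors in sparse pseudo-random graphs, \emph{Combinatorica} 24 (2004).
\bibitem{KO} D.~K\"uhn and D.~Osthus, On P\'osa's conjecture for random graphs, \emph{SIAM J. Discrete Math.} 26 (2012).
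\bibitem{McD} C.~McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.
\bibitem{Mont} R.~Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019).
\bibitem{Morris} P.~Morris, Clique factors in pseudorandom graphs, \emph{J. Eur. Math. Soc.} 27 (2025).
\bibitem{Nenadov} R.~Nenadov, Triangle-factors in pseudorandom graphs, \emph{Bull. London Math. Soc.} 51 (2019).
\bibitem{NP} R.~Nenadov and H.~T.~Pham, Short proof of the hypergraph container theorem, arXiv:2408.08514.
\bibitem{PSSS} H.~T.~Pham, A.~Sah, M.~Sawhney and M.~Simkin, A toolkit for robust thresholds, arXiv:2210.03064.
\bibitem{ST} D.~Saxton and A.~Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015).
\bibitem{SJ} A.~Sinclair and M.~Jerrum, Approximate counting, uniform generation and rapidly mixing Markov chains, \emph{Inform. and Comput.} 82 (1989).
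\end{thebibliography}

\end{document}
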